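\documentclass[12pt]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{{\sc Theorem}}
\newtheorem{lem}{{\sc Lemma}}
\newtheorem{cor}{{\sc Corollary}}
\newtheorem{defn}{{\sc Definition}}

\newcommand{\qed}{\hspace*{\fill} Q.E.D.}
\newcommand{\qqed}{\hspace*{\fill} $\Box$}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cO}{{\cal O}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\rk}{\mathop{\rm rank}}
\newcommand{\step}[2]{\par\vspace{5mm}\noindent{\sc Step #1. \quad}#2\par\vspace{3mm}\noindent}

\title{On foliations of a projective irreducible symplectic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matsushita's theorem describes the fibre spaces of a projective irreducible
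symplectic $2n$-fold $X$. We extend it to singular holomorphic foliations,
whose leaves may be transcendental. One compact leaf is enough. Such a leaf is
isotropic and is covered by an abelian variety, a birational model of $X$ has a
Lagrangian fibration over $\PP^n$, and the foliation is tangent to this
fibration unless the fibration is isotrivial. More generally, we list all
foliations on $X$ whose canonical class is not big.
\end{abstract}

\section{Introduction}

We work over $\CC$ with the following class of manifolds.

\begin{defn}
A simply connected compact K\"ahler manifold $X$ is irreducible symplectic if
$H^0(X,\Omega^2_X)=\CC\sigma$ with $\sigma$ nowhere degenerate. If $X$ is
projective, a model of $X$ is a projective irreducible symplectic manifold
together with a birational map from $X$.
\end{defn}

A fibre space structure of $X$ is a surjective morphism $f:X\to B$ with
connected fibres, where $B$ is normal and projective and $0<\dim B<\dim X=2n$.
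Matsushita \cite{mat1} proved that a general fibre has a finite unramified
cover by an abelian variety, and that $B$ is a $\QQ$-factorial log-terminal
Fano $n$-fold of Picard number one. The theorem now has the following form.

\begin{thm}[\cite{mat1,mat2,hwang,oa1}]\label{known}
For every fibre space structure $f:X\to B$ of a projective irreducible
symplectic $2n$-fold, a general fibre is an abelian variety, $\sigma$ vanishes
on the smooth locus of every subvariety of a fibre, and $B\cong\PP^n$.
\end{thm}

The assertion on $B$ is due to Hwang \cite{hwang} for smooth $B$ and to
\cite{oa1} in general; see also \cite{liu}. One calls $f$ a {\it Lagrangian
fibration}. It is {\it isotrivial} if the period map of its smooth fibres is
constant. Since $B$ is now known exactly, we improve the theorem by weakening
its hypothesis. We replace the morphism by a foliation.

\begin{defn}
A foliation of rank $r$ on $X$, $0<r<2n$, is a saturated subsheaf
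$\cF\subset T_X$ of rank $r$ which is closed under the Lie bracket. Its
canonical class is $K_\cF=-c_1(\cF)$. A compact leaf is a compact connected
submanifold $F$ such that $\cF$ is a subbundle of $T_X$ near $F$ and
$\cF|_F=T_F$.
\end{defn}

Nothing is assumed about the singularities of $\cF$ or about its other leaves.
A fibre space structure defines a foliation of which every general fibre is a
compact leaf. A model is isomorphic to $X$ in codimension one, so we identify
its line bundles, foliations and canonical classes with those of $X$. Four kinds
of foliations will appear.

\begin{defn}
Let $f:X'\to\PP^n$ be a Lagrangian fibration of a model of $X$. With respect to
$f$, a foliation $\cF$ of rank $r$ is
\begin{enumerate}
\item[(a)] vertical, if $r\le n$ and $\cF$ is generically spanned by the vector
fields $\sigma^{-1}(f^*\alpha)$, $\alpha\in{\cal A}$, for a subsheaf
${\cal A}\subset\Omega^1_{\PP^n}$ of rank $r$;
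\item[(b)] a pull-back, if $r>n$ and $\cF$ is the inverse image of a foliation
of rank $r-n$ on $\PP^n$;
\item[(c)] translation invariant, if $f$ is isotrivial and, in local
trivializations $D\times F_0$ of $f$ near a general fibre, $\cF$ is invariant
under the translations of $F_0$.
\end{enumerate}
Independently of any fibration, $\cF$ is
\begin{enumerate}
\item[(d)] of Kummer type, if $X$ is birational to the quotient of an abelian
variety $T$ by a finite group acting freely in codimension one, and $\cF$ is
induced by a linear Lagrangian foliation of $T$.
\end{enumerate}
\end{defn}

The only vertical foliation of rank $n$ is the fibration $f$ itself. Our first
result is Matsushita's theorem for a single leaf.

\begin{thm}\label{leaf}
Let $X$ be a projective irreducible symplectic $2n$-fold and $\cF$ a foliation
of rank $r$ on $X$ which has a compact leaf $F$. Then:
\begin{enumerate}
\item $F$ has a finite unramified cover by an abelian variety, and
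$\sigma|_F=0$. In particular $r\le n$.
\item Some model of $X$ has a Lagrangian fibration $f:X'\to\PP^n$ such that the
line bundle $f^*\cO(1)$, viewed on $X$, is numerically trivial on $F$.
\item $\cF$ is vertical or translation invariant with respect to $f$.
\end{enumerate}
Thus, if $r\ge n$ and $f$ is not isotrivial, $\cF$ is the foliation by the
fibres of $f$.
\end{thm}

We deduce it from a classification which needs no compact leaf.

\begin{thm}\label{class}
Let $\cF$ be a foliation on a projective irreducible symplectic manifold $X$.
Then $K_\cF$ is not big if and only if one of the following holds:
\begin{enumerate}
\item $\cF$ is vertical, a pull-back or translation invariant with respect to a
Lagrangian fibration of a model of $X$.
\item $\cF$ is of Kummer type.
\end{enumerate}
\end{thm}

\begin{cor}\label{dyn}
A foliation preserved by a birational self-map $g$ of $X$ of infinite order
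appears in Theorem \ref{class}. If $g^*$ has an eigenvalue of modulus greater
than one on $H^2(X,\CC)$, the foliation is of Kummer type.
\end{cor}

\noindent
{\sc Example. \quad}
All four kinds occur. An elliptic $K3$ surface $S$ gives a Lagrangian fibration
$S^{[n]}\to\PP^n$, and hence foliations (a) and, for $n\ge2$, (b). A general
fibre is a product of $n$ elliptic curves. If ${\cal A}$ is a subbundle near a
general point $b$ and ${\cal A}_b$ corresponds to $r$ of the factors, then the
vertical foliation has a compact leaf. So every $r\le n$ occurs in Theorem
\ref{leaf}.

Next let $S$ be the Kummer surface of a product $E\times E'$ of elliptic curves
with coordinates $z,z'$, and let $u$ be an even elliptic function on $E'$. The
form $dz+u(z')dz'$ defines a foliation on $S$, whose $n$-th power induces a
translation invariant foliation of rank $n$ on $S^{[n]}$. For constant $u$ it
is of Kummer type. If $u$ has $n$ distinct pairs of poles $\pm p_i$ away from
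the $2$-torsion points, the product of the fibres over the $p_i$ is a compact
leaf, although the foliation is not vertical. So the isotrivial exception in
Theorem \ref{leaf} is necessary in every dimension.

\vspace{5mm}
\noindent
{\sc Remark. \quad}
For $n=1$ the results belong to the birational theory of foliated surfaces
\cite{brunella}, and the Corollary to the work of Cantat and Favre \cite{cf}.
Amerik and Campana \cite{ac} studied rational fibrations whose fibres are not of
general type, and Hwang and Weiss \cite{hw} proved that a Lagrangian torus is a
fibre of an almost holomorphic fibration. Foliations with $K_\cF\equiv0$ are
studied in \cite{lpt,hp}. Our proofs use Theorem \ref{known} and the recent
solution of the SYZ conjecture (Theorem \ref{syz} below), so they do not give a
new proof for morphisms. The main new point is in Steps 4 and 5: a
non-isotrivial Lagrangian fibration allows no foliation intermediate between (a)
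and (b).

\vspace{5mm}
\noindent
{\sc Remark. \quad}
If $\cF$ has canonical singularities, the hypothesis of Theorem \ref{class} says
exactly that $\cF$ is not of general type. For worse singularities it is not
enough that the canonical class fail to be big on some blow-up of $X$. On the
$K3$ surface $w^2=x^6+y^6+z^6$, the pencil $(x:y)$ has ample $K_\cF=\cO(2)$, so
it is not in our list. But it is an isotrivial pencil of genus two, so it has
Kodaira dimension one after reduction of singularities \cite{brunella}. We do
not treat non-projective manifolds or non-integrable subsheaves of $T_X$.

\section{Proof of Theorems}

We begin with the main results quoted in the proof. Let $q$ be the
Beauville--Bogomolov form of $X$ \cite{beauville,fujiki}. It is the same on all
models, has signature $(1,\rho-1)$ on $NS(X)$, and satisfies
$\alpha^{2n}=c\,q(\alpha)^n$ with $c>0$. Polarization gives, with $c'>0$,
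\begin{eqnarray}
H^{2n-1}.D&=&c\,q(H)^{n-1}q(H,D),\label{f1}\\
D.L^n.A^{n-1}&=&c'q(D,L)\,q(A,L)^{n-1}\qquad\mbox{if }q(L)=0.\label{f2}
\end{eqnarray}
Let ${\cal C}\subset NS(X)_{\mathbb R}$ be the closed positive cone. It is
self-dual, its interior consists of big classes \cite{huy1}, and two orthogonal
nonzero elements of ${\cal C}$ are proportional and isotropic.

\begin{thm}[Boucksom {\cite[Section 4]{boucksom}}]\label{zar}
A pseudo-effective class $D\in NS(X)_\QQ$ has a unique decomposition $D=P+N$
with the following properties. The class $P\in{\cal C}$ is rational and
$q(P,E)\ge0$ for every prime divisor $E$. The divisor $N$ is an effective
$\QQ$-divisor whose components $N_i$ are orthogonal to $P$ and have negative
definite Gram matrix. Moreover $D$ is big if and only if $q(P)>0$.
\end{thm}

\begin{thm}[\cite{oa2}; see also \cite{em}]\label{syz}
On an irreducible symplectic manifold, projective or not, a nef line bundle $L$
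with $c_1(L)\ne0$ and $q(L)=0$ is semiample.
\end{thm}

\begin{thm}[Bakker \cite{bakker}, Varvak \cite{var1}]\label{var}
If a Lagrangian fibration $X\to\PP^n$ is not isotrivial, its period map is
generically immersive, and the monodromy representation on the first complex
cohomology of a smooth fibre is irreducible.
\end{thm}

A short proof of the irreducibility is also contained in the proof of
\cite[Proposition 2.4]{fwz}. The last tool is a theorem of Ax--Schanuel type.

\begin{thm}[{\cite[Theorem A]{bcfn}}]\label{ax}
Let $G$ be a semisimple complex algebraic group and ${\cal P}\to Y$ a principal
$G$-bundle over a smooth variety, with an algebraic flat connection whose
differential Galois group is $G$. Let $\Sigma\subset{\cal P}$ be a subvariety,
and ${\cal V}$ an irreducible component of its intersection with a horizontal
leaf. If $\dim\Sigma<\dim{\cal V}+\dim G$, then the image of ${\cal V}$ in $Y$
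lies in an irreducible subvariety on whose smooth locus the differential Galois
group is a proper subgroup of $G$.
\end{thm}

For a Gauss--Manin connection the differential Galois group is the Zariski
closure of the monodromy group, because the singularities are regular.

The proof has six steps.
\begin{enumerate}
\item The positive part $P$ of $K_\cF$ and the choice of a model;
\item The case $P=0$;
\item The monodromy of a non-isotrivial Lagrangian fibration;
\item Subbundles of its Hodge bundle;
\item The case $P\ne0$, Theorem \ref{class} and Corollary \ref{dyn};
\item Compact leaves and Theorem \ref{leaf}.
\end{enumerate}

\step{1}{The positive part of $K_\cF$ and the choice of a model.}%
The following consequence of Theorem \ref{syz} is standard.

\begin{lem}\label{model}
Let $D\in{\cal C}$ be a nonzero rational class with $q(D,E)\ge0$ for every
prime divisor $E$. Then $D$ is semiample on a model $X'$. If $q(D)=0$, it is a
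positive multiple of $f^*\cO(1)$ for a Lagrangian fibration $f:X'\to\PP^n$.
\end{lem}
{\sc Proof of lemma. \quad}
We may take $D$ integral. We first show that a multiple of $D$ is effective.
This is clear if $q(D)>0$. If $q(D)=0$, a very general small deformation
$(X_t,D_t)$ of the pair has $NS(X_t)_\QQ=\QQ D_t$. Then $D_t$ has degree zero
on every curve and lies in the closure of the positive cone, so it is nef
\cite{huy2}. By Theorem \ref{syz} a multiple of $D_t$ is effective. Baire's
theorem and semicontinuity give the same conclusion on $X$.

Now take $D$ effective and run the minimal model program for
$(X,\varepsilon D)$, with $\varepsilon$ small. Suppose that the contraction of
an extremal ray $R$ contracts a prime divisor $E$. By (\ref{f1}), $E$ is
orthogonal to all classes pulled back from the target. Hence $R$ is spanned by
the linear form $q(E,\cdot)$, the sign being fixed by ample classes, and
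$D.R\ge0$. So every step of the program is a flop. A flop produces another model
\cite{namikawa}, and the sequence terminates \cite{mz}. Thus $D$ is nef on a
model. We conclude by the base point free theorem if $q(D)>0$, and by Theorems
\ref{syz} and \ref{known} if $q(D)=0$.
\qqed

\vspace{3mm}
In codimension one $\cF^*$ is a quotient of $\Omega^1_X$. As $K_X=0$, the class
$K_\cF$ is pseudo-effective by \cite[Theorem 1.2]{cp}. From now on we write
$$
K_\cF=P+N
$$
as in Theorem \ref{zar}. It fails to be big exactly when $q(P)=0$.

\step{2}{If $P=0$, then $\cF$ is of Kummer type.}%
Let $A$ be ample. Choose $H=A+\sum c_iN_i$ orthogonal to all $N_i$. The Gram
matrix of the $N_i$ is negative definite with non-negative entries off the
diagonal, so $c_i\ge0$. Hence $q(H)>0$ and $H$ satisfies the assumption of
Lemma \ref{model}. We obtain a birational morphism $X'\to\bar X$ from a model
to a normal projective variety. It contracts every $N_i$ by (\ref{f1}). The
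variety $\bar X$ has canonical singularities and trivial canonical class. Its
reflexive two-forms extend to $X'$ \cite{gkkp}, so they are multiples of
$\sigma$. The induced foliation $\bar\cF$ has $K_{\bar\cF}\sim_\QQ0$.

The tangent sheaf of $\bar X$ is polystable of slope zero \cite{guenancia}.
Therefore the saturated subsheaf $\bar\cF$, which has slope zero, is a direct
summand:
$$
T_{\bar X}=\bar\cF\oplus{\cal G}.
$$
The components of $\sigma$ in $\bigwedge^2\bar\cF^*$ and in
$\bigwedge^2{\cal G}^*$ are degenerate reflexive two-forms, so they vanish. Thus
both summands are Lagrangian.

By the decomposition theorem \cite[Theorem 1.5]{hp}, $\bar X$ has a finite cover
$Y=T\times\prod Y_j$, unramified in codimension one, where $T$ is an abelian
variety and each $Y_j$ is a possibly singular Calabi--Yau or irreducible
symplectic variety. Each $Y_j$ has stable tangent sheaf and no nonzero reflexive
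one-form \cite{gkp}. Let $p$ be the projector of $T_Y$ onto the pull-back of
$\bar\cF$.

On a general slice $Y_j\times\{\mbox{point}\}$, the sheaf $T_Y$ is the sum of
$T_{Y_j}$ and a trivial bundle. Since $Y_j$ has no one-form, $p$ preserves
$T_{Y_j}$, and by stability it acts there as $0$ or $1$. So the slice is
isotropic. On the other hand, the K\"unneth formula shows that the pull-back of
$\sigma$ is a sum of forms on the factors, so it is nondegenerate on the smooth
part of the slice. Hence there is no factor $Y_j$, and $Y=T$.

The Galois closure of $T\to\bar X$ is unramified over $T$ by purity, so we may
assume that $T\to\bar X$ is Galois. On $T$ the projector $p$ is constant. Thus
$\cF$ is of Kummer type.

\step{3}{The monodromy of a non-isotrivial Lagrangian fibration.}%
In Steps 3 and 4, $f:X\to\PP^n$ is a Lagrangian fibration which is not
isotrivial, and $U\subset\PP^n$ is the open set over which it is smooth. Let
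$\cH$ be the bundle on $U$ with fibres $H^1(f^{-1}(b),\CC)$. It carries the
Gauss--Manin connection $\nabla$, a flat symplectic form given by a
polarization, and the Lagrangian subbundle $\cH^{1,0}$. Let $V$ be a very general
fibre of $\cH$, $\Gamma\subset Sp(V)$ the monodromy group, and $G$ its Zariski
closure.

By the semisimplicity theorem and the theorem of the fixed part \cite{del1}, the
Lie algebra $\fg$ of $G$ is semisimple, it is a sub-Hodge structure of
${\rm End}\,V$, and the differential of the period map has values in
$\fg^{-1,1}$. By Theorem \ref{var},
\begin{equation}\label{dimg}
\dim\fg^{-1,1}\ge n.
\end{equation}
We claim no novelty for the next two lemmas, which we need for every $n$ and
without any genericity assumption on $X$. For related statements see
\cite{var2} and \cite[Lemma 2.2, Proposition 2.4]{fwz}. The first half of the
proof of Lemma \ref{mono} follows \cite{fwz}.

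\begin{lem}\label{local}
$\Gamma$ is generated by elements $\tau$ with $\rk(\tau-1)\le2$.
\end{lem}
{\sc Proof of lemma. \quad}
Let $\ell$ be a general line. Then $f^{-1}(\ell)$ is smooth, and by Zariski's
theorem $\Gamma$ is generated by the local monodromies $\tau$ at the points
$b\in\ell\setminus U$. Fix $b$ and put $Y=f^{-1}(b)_{\rm red}$.

Let $t_1,\dots,t_{n-1}$ be affine equations of $\ell$ near $b$. The Hamiltonian
vector fields of the $f^*t_j$ commute and are tangent to the fibres. They are
independent at every point of $Y$, because $f^{-1}(\ell)$ is smooth. The Zariski
closure $J$ of their flows in ${\rm Aut}^0(Y)$ is a connected commutative
algebraic group all of whose orbits have dimension at least $n-1$. A closed
orbit is thus an abelian variety $Z$ with $\dim Z\ge n-1$.

Pull back an ample class by the action $J\times Y\to Y$, and take the K\"unneth
component $\eta\in H^1(J,\QQ)\otimes H^1(Y,\QQ)$. The orbit map $J\to Z\subset
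Y$ sends $\eta$ to a tensor in $H^1(J,\QQ)^{\otimes2}$, which is the pull-back
of the nondegenerate alternating form given by the ample class on $Z$. As
$H^1(Z,\QQ)\to H^1(J,\QQ)$ is injective, this tensor has rank $2\dim Z$. Hence
$b_1(Y)\ge2n-2$.

For a small disc $D\subset\ell$ around $b$, the manifold $f^{-1}(D)$ retracts
onto $Y$. The group $H_1(f^{-1}(D)\setminus Y,\QQ)$ maps onto
$H_1(f^{-1}(D),\QQ)$. It is spanned by the homology of a smooth fibre and by a
small loop around a component of $Y$, and this loop is trivial in $f^{-1}(D)$.
Dually, $H^1(Y,\CC)$ injects into the $\tau$-invariant part of $V$. So this part
has codimension at most two.
\qqed

\begin{lem}\label{mono}
Either $G=Sp(V)$, or $V$ is the orthogonal sum of $n$ planes $V_i$ which are
permuted transitively by $G$, and $G^0=\prod SL(V_i)$.
\end{lem}
{\sc Proof of lemma. \quad}
The case $n=1$ is clear, so let $n\ge2$. Since $V$ is irreducible, $G$ permutes
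the isotypic components $V_i$ of the $\fg$-module $V$ transitively. None of them
is trivial. If there are several, a generator $\tau$ moves some $V_i$, and
$\tau-1$ is injective on it. So the $V_i$ are pairwise non-isomorphic modules of
dimension two, which gives the second alternative.

Otherwise $V=M\otimes\CC^m$ with $M$ an irreducible $\fg$-module, and every
element of $G$ has the form $a\otimes a'$. If $m>1$, some generator $\tau$ has
non-scalar $a'$. If $w$ is not an eigenvector of $a'$, then $\tau-1$ is
injective on $M\otimes w$. So $\dim M=2$ and $\fg={\mathfrak{sl}}_2$, contrary
to (\ref{dimg}). Hence $V$ is irreducible under $\fg$.

Write $\fg=\fg_1\oplus\dots\oplus\fg_s$ with $\fg_j$ simple, and
$V=M_1\otimes\dots\otimes M_s$. The operator $h$ which is $1$ on $V^{1,0}$ and
$-1$ on $V^{0,1}$ normalizes $\fg$, so it lies in $\fg$ by Schur's lemma. It has
only two eigenvalues, so it lies in one factor, say $\fg_1$. The Weil operator
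induces a Cartan involution, so the other factors are compact over
${\mathbb R}$. No nontrivial $\QQ$-factor of $G^0$ is compact, since the integral
group $\Gamma\cap G^0$ would have finite and Zariski dense image in its adjoint
group. So $\fg$ is simple over $\QQ$ and the $M_j$ are Galois conjugate. In
particular they have the same dimension $d$, and $s$ is odd because $V$ is
symplectic.

A non-scalar generator $\tau$ does not centralize $\fg$. So $\fg$ contains a
nonzero element $\tau\xi\tau^{-1}-\xi$, which has rank at most $4$. The elements
of rank at most $4$ form a closed invariant cone in $\fg$. By Borel's fixed
point theorem this cone contains a long root vector of some $\fg_j$. Hence
$d^{s-1}\le4$. If $s>1$, then $s=3$ and $d=2$, so $\fg_1={\mathfrak{sl}}_2$,
again contrary to (\ref{dimg}).

Thus $\fg$ is simple. Since $h$ has two eigenvalues, $\fg$ is classical and $V$
is minuscule \cite[1.3]{del2}. Apart from the standard representation of a
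symplectic algebra, the symplectic representations of this kind are
$\bigwedge^k\CC^{2k}$ with $k\ge3$ odd, and some spin or half-spin
representations of dimension at least $32$. A long root vector has rank
$\binom{2k-2}{k-1}\ge6$ in the former and $\frac14\dim V\ge8$ in the latter.
Therefore $G=Sp(V)$.
\qqed

\step{4}{Subbundles of the Hodge bundle.}%
We show that no algebraic subbundle of $\cH^{1,0}$ is flat even in one
direction.

\begin{lem}\label{flat}
Let $U_0\subset U$ be a dense Zariski open set, $W\subset\cH^{1,0}|_{U_0}$ a
nonzero algebraic subbundle, and $v$ a nowhere vanishing algebraic vector field
on $U_0$. Then $\nabla_vW\not\subset W$.
\end{lem}
{\sc Proof of lemma. \quad}
Assume $\nabla_vW\subset W$. Then the derivative of the period map
$\theta(v):\cH^{1,0}\to\cH/\cH^{1,0}$ kills $W$.

Suppose first that $G^0=\prod SL(V_i)$. On the finite Galois cover of $U_0$
defined by $G/G^0$, the bundle $\cH$ is the sum of $n$ flat subbundles $\cH_i$ of
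rank two. They are compatible with the Hodge decomposition, since $h$ normalizes
$\fg$. Each $\cH_i^{1,0}$ is a line bundle, and $\theta(v)$ is the direct sum of
maps $\theta_i(v):\cH_i^{1,0}\to\cH_i/\cH_i^{1,0}$. The set of $i$ for which the
projection $W\to\cH_i^{1,0}$ is not identically zero is nonempty and stable
under the Galois group, so it contains every $i$. Hence $\theta_i(v)=0$ for all
$i$. This contradicts the generic immersivity of the period map.

Suppose next that $G=Sp(V)$. We claim that, for a very general $b\in U_0$, the
monodromy is Zariski dense in $G$ on the smooth locus of every irreducible
subvariety $Z\subset U_0$ of positive dimension through $b$. Indeed, the
subvarieties of $U_0$ can be arranged in countably many families over smooth
irreducible bases $S$, in such a way that their smooth loci form a topological
fibre bundle ${\cal Z}\to S$. As $b$ is very general, $Z$ belongs to a family
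with ${\cal Z}\to U_0$ dominant. The image of $\pi_1({\cal Z})$ has finite index
in $\pi_1(U_0)$ and normalizes the image of $\pi_1(Z_{\rm reg})$. So the Zariski
closure of the monodromy of $Z_{\rm reg}$ is normal in $G$, and it is finite or
equal to $G$. If it were finite, the period map would be constant on $Z$ by the
theorem of the fixed part. But the period map is immersive at $b$. This proves
the claim.

Fix such a point $b$ and take $V=\cH_b$. Let ${\cal P}\to U_0$ be the principal
bundle of symplectic isomorphisms $\varphi:V\to\cH_y$, and put
$$
\Sigma=\{(y,\varphi)\in{\cal P}\mid\varphi(W_b)=W_y\}.
$$
The spaces $W_y$ are isotropic, of some dimension $j$ with $1\le j\le n$. The
group $G$ acts transitively on the variety of such subspaces of $V$, which has
dimension $j(2n-j)-j(j-1)/2\ge n$. Therefore
$$
\dim\Sigma\le n+(\dim G-n)=\dim G.
$$
Let $\gamma$ be the germ of the integral curve of $v$ through $b$. As $W$ is
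parallel along $\gamma$, the horizontal lift of $\gamma$ through $(b,{\rm id})$
lies in $\Sigma$. It is contained in a component ${\cal V}$ as in Theorem
\ref{ax} with $\dim{\cal V}\ge1$. So $\gamma$ lies in an irreducible subvariety
whose monodromy is not Zariski dense in $G$. This contradicts the claim.
\qqed

\step{5}{The case $P\ne0$, Theorem \ref{class} and Corollary \ref{dyn}.}%
We now allow $f$ to be isotrivial.

\begin{lem}\label{three}
Let $f:X\to\PP^n$ be a Lagrangian fibration and $L=f^*\cO(1)$. A foliation $\cF$
with $q(K_\cF,L)=0$ is vertical, a pull-back or translation invariant.
\end{lem}
{\sc Proof of lemma. \quad}
We use the following observation. On a polarized projective manifold, let
${\cal S}$ be a subsheaf of rank $k$ of a trivial bundle. Its Pl\"ucker
coordinates are sections of $(\det{\cal S})^{-1}$, not all zero, so
$\deg{\cal S}\le0$. If equality holds, each of these sections is zero or
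vanishes nowhere. Then ${\cal S}$ is a constant subbundle wherever it is locally
free.

Let ${\cal K}$ and ${\cal I}$ be the kernel and the image of
$df:\cF\to f^*T_{\PP^n}$. On a general fibre, outside codimension two, they are
locally free subsheaves of the tangent and the normal bundle of the fibre. Both
bundles are trivial. By (\ref{f2}) the degrees of ${\cal K}$ and ${\cal I}$ on
the fibre add up to zero, so both are constant subbundles.

Hence there are a dense Zariski open set $U_0$ over which $f$ is smooth,
algebraic subbundles ${\cal A}\subset\Omega^1_{U_0}$ and
${\cal E}\subset T_{U_0}$, and a closed algebraic set $\Xi\subset f^{-1}(U_0)$
meeting every fibre in codimension at least two, with the following property.
Outside $\Xi$, $\cF$ is a subbundle of $T_X$ and there is an exact sequence
$$
0\to\sigma^{-1}(f^*{\cal A})\to\cF\to f^*{\cal E}\to0.
$$
Let $W\subset\cH^{1,0}=f_*\Omega^1_{X/U_0}$ be the bundle of one-forms on the
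fibres which vanish on ${\cal K}=\sigma^{-1}(f^*{\cal A})$. If ${\cal E}=0$,
then $\cF$ is vertical. If ${\cal E}\ne0$ and $W=0$, then
$\cF=df^{-1}(f^*{\cal E})$. In this case ${\cal E}$ is closed under the bracket
because $\cF$ is, so $\cF$ is a pull-back.

Suppose that ${\cal E}$ and $W$ are both nonzero. After shrinking $U_0$, choose a
nowhere vanishing algebraic section $v$ of ${\cal E}$. We show that
$\nabla_vW\subset W$. Let $\gamma$ be a small integral disc of $v$, with a
coordinate $t$ such that $v=\partial/\partial t$, and put
$X_\gamma=f^{-1}(\gamma)$. Outside $\Xi$, the bundle
$\cF_\gamma=\cF\cap T_{X_\gamma}$ is involutive, and
$$
T_{X_\gamma}/\cF_\gamma\cong T_{X_\gamma/\gamma}/{\cal K}.
$$
So a section $\alpha$ of $W$ over $\gamma$ lifts uniquely to a holomorphic
one-form $\tilde\alpha$ on $X_\gamma\setminus\Xi$ which vanishes on
$\cF_\gamma$. By Hartogs' theorem $\tilde\alpha$ extends to $X_\gamma$. Its
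restriction to every fibre is closed, so $d\tilde\alpha=dt\wedge\beta$ for a
holomorphic relative one-form $\beta$. By the definition of the Gauss--Manin
connection, $\beta$ represents $\nabla_v\alpha$. Take local sections $\tilde v$
of $\cF_\gamma$ lifting $v$, and $a$ of ${\cal K}$. Then
$$
\beta(a)=d\tilde\alpha(\tilde v,a)=-\tilde\alpha([\tilde v,a])=0.
$$
Thus $\beta$ is a section of $W$, as asserted.

By Lemma \ref{flat}, $f$ is isotrivial. In a local trivialization
$D\times F_0$, the restriction of $T_X$ to each fibre is trivialized by
translation invariant vector fields. The restriction of $\cF$ has degree zero,
so it is a constant subbundle by the observation above. Hence $\cF$ is
translation invariant.
\qqed

\vspace{3mm}
\noindent
{\sc Proof of Theorem \ref{class}. \quad}
Suppose that $K_\cF$ is not big. If $P=0$, apply Step 2. Otherwise $q(P)=0$, and
Lemma \ref{model} gives a Lagrangian fibration of a model with $L$ proportional
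to $P$. Since $q(K_\cF,P)=q(P)=0$, Lemma \ref{three} applies.

Conversely, in cases (a), (b) and (c) the class $K_\cF$ is trivial on a general
fibre of $f$, so it is not big. In case (d), let $\bar X$ be the quotient of
$T$. The pull-back of $\sigma^n$ to $T$ is a nonzero holomorphic top form, so it
vanishes nowhere. On the other hand $\sigma^n$ vanishes along every divisor
which is exceptional over the smooth variety $X$. So $X\dashrightarrow\bar X$
extracts no divisor, and it sends big classes to big classes. The image of
$K_\cF$ is torsion, hence $K_\cF$ is not big.
\qed

\vspace{3mm}
\noindent
{\sc Proof of Corollary \ref{dyn}. \quad}
The Hodge isometry $g^*$ fixes $K_\cF$, hence also $P$. If $q(P)>0$, then $g^*$
preserves a lattice and a positive definite form on $H^2(X,{\mathbb R})$, so it
has finite order. The birational self-maps acting trivially on $H^2$ form a
finite group \cite[Section 9]{huy1}, so $g$ would have finite order. Thus
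$q(P)=0$. If $P\ne0$, then $g^*$ fixes a nonzero isotropic vector of the
Lorentzian space $H^{1,1}(X,{\mathbb R})$, and all its eigenvalues on $H^2$ have
modulus one. So the second assertion follows from Step 2.
\qed

\step{6}{Compact leaves and Theorem \ref{leaf}.}%
Let $F$ be a compact leaf and ${\cal N}$ its normal bundle. The Bott connection
makes ${\cal N}$ flat. As $K_X=0$, we get $K_\cF|_F=K_F=\det{\cal N}\equiv0$. By
the Bogomolov decomposition theorem \cite{beauville}, $F$ has a finite
unramified cover $F_1\times F_2$, where $F_1$ is an abelian variety and $F_2$ is
simply connected. This cover has abelian fundamental group. So on it ${\cal N}$,
and hence every $S^k{\cal N}^*$, is a successive extension of numerically trivial
line bundles. Note that a nonzero section of such an extension vanishes nowhere.

Fix an ample class $A$ and put $\deg_FD=D.A^{r-1}.F$. If $D$ is effective, the
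lowest order term of its equation along $F$ is a nonzero section of
$S^k{\cal N}^*\otimes\cO(D)|_F$ for some $k\ge0$. So the pull-back of $D$ to
$F_1\times F_2$ is numerically equivalent to an effective divisor. Therefore
\begin{equation}\label{deg}
\deg_FD\ge0,\quad\mbox{with equality only if }D|_F\equiv0.
\end{equation}
It follows that $\deg_F$ is non-negative on pseudo-effective classes and
positive on big ones. Since $\deg_FK_\cF=0$, the class $K_\cF$ is not big, and
$\deg_FP=0$.

\begin{lem}\label{iso}
$\sigma|_F=0$, and $F_2$ is a point.
\end{lem}
{\sc Proof of lemma. \quad}
If $P=0$, then $\cF$ is Lagrangian by Step 2, so $\sigma|_F=0$. Otherwise Lemma
\ref{model} gives $f:X'\to\PP^n$ with $L=f^*\cO(1)$ proportional to $P$, and
$L|_F\equiv0$ by (\ref{deg}). The leaf may lie in the base locus of $L$ on $X$,
so we pass to the blow-up $\hat X$ of $X$ along $F$. Let $\hat F$ be the inverse
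image of $F$. It is a prime divisor, namely the bundle of lines in ${\cal N}$.

Let $s_0,\dots,s_n\in H^0(X,L)$ be the pull-backs of the coordinates, and $k$
the least of their orders of vanishing along $F$. Their terms of order $k$ are
sections $\bar s_i$ of $S^k{\cal N}^*\otimes L|_F$. These define the restriction
$\psi:\hat F\dashrightarrow\PP^n$ of the rational map
$\hat X\dashrightarrow\PP^n$. Let $Z$ be the closure of the image of $\psi$.

For a homogeneous polynomial $R$ of degree $e$, the section
$R(\bar s_0,\dots,\bar s_n)$ of $S^{ke}{\cal N}^*\otimes L^e|_F$ is zero or
vanishes at no point of $F$. So the image under $\psi$ of each fibre of
$\hat F\to F$ has the same homogeneous ideal as $Z$. Hence
$\hat F\dashrightarrow F\times Z$ is dominant.

The map $\hat X\dashrightarrow X'$ is a morphism along a dense open subset of
$\hat F$, and the symplectic forms of $X$ and $X'$ have the same pull-back to
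$\hat X$. A general fibre of $\psi$ in this open set dominates $F$ and is mapped
into a fibre of $f$. By Theorem \ref{known} the pull-back of $\sigma$ vanishes
on it. Thus $\sigma|_F=0$.

In both cases $\sigma$ induces a surjection ${\cal N}\to\Omega^1_F$. The flat
bundle ${\cal N}$ is trivial on the simply connected slices
$\{\mbox{point}\}\times F_2$, so $\Omega^1_{F_2}$ is globally generated. But
$F_2$ has no nonzero holomorphic one-form. Hence it is a point.
\qqed

\vspace{3mm}
This proves assertion 1 of Theorem \ref{leaf}, and also assertion 2 when
$P\ne0$.

Let $P=0$, so that $F$ is Lagrangian. Write $F=\tilde F/\Lambda$, where
$\tilde F$ is an abelian variety and the finite group $\Lambda$ acts freely and
contains no nonzero translation. The covering extends to a tubular neighbourhood
of $F$. In the covering space, which inherits a hyperk\"ahler metric from $X$,
$\tilde F$ is a Lagrangian torus. Its normal bundle is trivial and its
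deformations are unobstructed \cite{voisin,hitchin}. So they fibre a
neighbourhood of $\tilde F$, equivariantly for $\Lambda$, over a smooth germ with
tangent space $H^0(\tilde F,\Omega^1_{\tilde F})$. The group $\Lambda$ acts
faithfully on this space. Hence a general fibre embeds into $X$ as a Lagrangian
torus $F'$, homologous to $|\Lambda|F$.

By \cite{hw}, $F'$ is a fibre of an almost holomorphic Lagrangian fibration of
$X$. The pull-back $D$ of a very ample class of its base is nonzero and movable.
It is trivial on a general fibre, so it is not big, $q(D)=0$ and $\deg_FD=0$.
Lemma \ref{model} gives $f:X'\to\PP^n$ with $L=f^*\cO(1)$ proportional to $D$,
and $L|_F\equiv0$ by (\ref{deg}). This completes the proof of assertion 2.

Finally write $\deg_F=q(\delta,\cdot)$ with $0\ne\delta\in NS(X)_\QQ$. This
linear form is non-negative on ${\cal C}$, so $\delta\in{\cal C}$. Since
$q(\delta,L)=0$, the classes $\delta$ and $L$ are proportional. Hence
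$q(K_\cF,L)=0$ and Lemma \ref{three} applies on $X'$. As $r\le n$, the foliation
is not a pull-back. This proves assertion 3, and Theorem \ref{leaf} follows.
\qed

\end{document}
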